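\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\W}{\mathcal W}
\newcommand{\EE}{\mathcal E}
\newcommand{\ee}{\mathfrak e}
\newcommand{\loc}{\mathfrak l}
\newcommand{\p}{\partial}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sn}{sn}

\begin{document}

\title[Charged zigzag walls in films of fixed thickness]{The zigzag law for charged domain walls in ferromagnetic films of fixed thickness}
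\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three--dimensional micromagnetic energy of a uniaxial film in which two head--on domains meet within a strip of half--width $w$. The thickness and the material constants are arbitrary and fixed, and $w\to\infty$. In units of the thickness, the least energy per unit length of the strip is
\[
\sqrt{\tfrac{8}{\pi}\,\sigma\ln w}\;+\;\mathrm{const}\;+\;o(1),
\]
where $\sigma$ is the energy per unit length of the optimal uncharged $180^\circ$ wall. We obtain the constant from a $\Gamma$--limit, which is a Coulomb energy on monotone profiles. We prove that minimizers are zigzag walls with opening angle asymptotic to $\sqrt{2\pi\sigma/\ln w}$, and we determine their extent and the local spacing of their teeth. In the absence of a net external field the teeth are distributed according to the arcsine law, so that the regular sawtooth is not optimal. No assumption is made on the internal structure of the wall.
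\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of main results}

When two domains of a uniaxial film meet head--on, the wall between them carries magnetic charge and folds into a zigzag \cite{HS}. A theory of this pattern should explain why it forms and predict its angle, amplitude and period in terms of the film. In the physics literature these questions are treated by optimizing over prescribed shapes, or by simulation \cite{Freiser,Hubert,Man,CZ,LDZ}. In this paper we derive the zigzag from the Landau--Lifshitz energy, for every uniaxial film with in--plane easy axis, in the limit of a wide sample.

\medskip

The closest rigorous result is due to Kn\"upfer and Shi \cite{KS}. They consider a two--dimensional model with $\Sp^1$--valued magnetization and show that it $\Gamma$--converges to an anisotropic line energy. Their regime is that $\lambda=t|\ln\epsilon|/(2\pi d\sqrt Q)$ stays fixed as $\epsilon\to0$. Here $t$ is the thickness, $d$ the exchange length, $Q$ the quality factor and $\epsilon$ the ratio of wall width to sample width. For $\lambda>1$ zigzags minimize the limit energy, but so do many other curves, including the straight one. Moreover, for a given material the film has to become thinner as the sample becomes wider. For a \emph{given film} one has $\lambda\to\infty$, and the reduction to two dimensions is lost: the wall can be a N\'eel, cross--tie or asymmetric Bloch wall, and its optimal structure is not known in general (see \cite{Otto,DIO,ARS}). Zigzag patterns inside uncharged walls are studied in \cite{IM}, and head--to--head walls in narrow strips in \cite{MMNS}.

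\medskip

\textbf{Setting.} We measure lengths in units of the thickness and fix $d,Q,\ell>0$. Let $\T_P=\R/P\mathbb Z$ and $\Sigma_P=\R\times\T_P$. The film is $\Omega_w=\Sigma_{w\ell}\times(0,1)$, and we write $x=(x',x_3)$. Magnetizations are extended by zero outside the layer $\{0<x_3<1\}$, whose characteristic function is $\chi$. The admissible class is
\[
\A_w=\big\{m\in H^1_{\rm loc}(\overline{\Omega}_w;\Sp^2)\ :\ m=\pm e_1\text{ for }\pm x_1\ge w\big\}.
\]
As in \cite{KS}, the total charge is compensated by a background. We fix $M\in C^1(\Sigma_\ell;\R^2)$ with $M=\pm e_1$ for large $\pm y_1$, and put $M_w(x)=\chi\,(M(x'/w),0)$. The energy is
\begin{equation}\label{E}
E_w[m]=\int\loc(m)\,dx+S[m-M_w],\qquad \loc(m)=d^2|\nabla m|^2+Q(m_2^2+m_3^2),
\end{equation}
where $\loc(m)=0$ outside the layer. The stray field energy of $f\in L^2$ is $S[f]=\int|h|^2dx$, where $-h$ is the $L^2$--projection of $f$ onto gradients and the integral extends over all $x_3\in\R$.

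The film enters our results through one number. Let $\W_P$ be the set of $m\in H^1_{\rm loc}(\T_P\times\R\times[0,1];\Sp^2)$ with $m=\pm e_1$ for large $\pm x_2$. These are walls parallel to the easy axis with an arbitrary $P$--periodic internal structure. We define the \emph{energy of the uncharged wall} by
\begin{equation}\label{sigma}
\sigma=\inf_{P>0}\ \inf_{m\in\W_P}\frac{\EE[m]}P,\qquad \EE[m]=\int\loc(m)\,dx+S\big[m-\chi\sgn(x_2)e_1\big].
\end{equation}
A field of the form $\chi s(x_2)e_1$ is divergence free, so the subtraction does not affect the stray field. Estimate \eqref{MM} below and comparison with a one--dimensional Bloch wall give $4d\sqrt Q\le\sigma\le4d\sqrt{1+Q}$. Throughout the paper,
\begin{equation}\label{a}
\La=\ln w,\qquad N=w\ell,\qquad a=\sqrt{\frac{2\La}{\pi\sigma}},\qquad\text{so that}\quad 2\sigma a=\frac{4\La}{\pi a}=\sqrt{\frac{8\sigma\La}\pi}.
\end{equation}

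\medskip

\textbf{Main results and discussion.} For $m_w\in\A_w$ we write $m_w\wto v$ if the functions $y\mapsto\int_0^1(m_w\cdot e_1)(wy,x_3)\,dx_3$ converge to $v$ weakly$^*$ in $L^\infty(\Sigma_\ell)$. The limit problem is
\begin{gather*}
\A_0=\big\{v\in L^\infty(\Sigma_\ell):\ v=\pm1\text{ for }\pm y_1>1,\ \ \p_1v\ge0\big\},\\
E_0[v]=\frac12\int_{\Sigma_\ell}\big||\nabla|^{-\frac12}(\p_1v-\nabla\cdot M)\big|^2dy\ \in[0,\infty].
\end{gather*}

\begin{theorem}[$\Gamma$--convergence]\label{thm1}
Let $d,Q,\ell>0$ and let $G_w[m]=\frac1wE_w[m]-\ell\sqrt{\frac8\pi\sigma\ln w}$. As $w\to\infty$ the following holds.
\begin{enumerate}
\item[(i)] If $m_w\in\A_w$ and $G_w[m_w]\le C$, then $m_w\wto v$ along a subsequence, with $v\in\A_0$.
\item[(ii)] If $m_w\wto v\in\A_0$, then $\liminf G_w[m_w]\ge E_0[v]$.
\item[(iii)] For each $v\in\A_0$ there are $m_w\in\A_w$ with $m_w\wto v$ and $\limsup G_w[m_w]\le E_0[v]$.
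\end{enumerate}
In particular,
\[
\frac1{w\ell}\inf_{\A_w}E_w=\sqrt{\tfrac8\pi\,\sigma\ln w}+\frac1\ell\min_{\A_0}E_0+o(1).
\]
\end{theorem}

For comparison, a straight charged wall has energy about $\frac2\pi\ln w$ per unit length. The second theorem describes the minimizers. We allow an applied field $w^{-1}H(x'/w)e_1$ with $H\in C(\Sigma_\ell)$, and set
\[
E_w^H[m]=E_w[m]-\frac2w\int_{\{|x_1|<w\}}H\Big(\frac{x'}w\Big)m_1\,dx,\qquad E_0^H[v]=E_0[v]-2\int_{\{|y_1|<1\}}Hv\,dy.
\]
The functional $E_0^H$ has a unique minimizer $v_*\in\A_0$ (Proposition \ref{prp-limit}). Let $p_*$ be the $y_1$--marginal of the probability measure $\frac1{2\ell}\p_1v_*$.

\begin{theorem}[Minimizers are zigzags]\label{thm2}
Let $m_w\in\A_w$ satisfy $E_w^H[m_w]\le\inf_{\A_w}E_w^H+o(w)$, and let
\[
\gamma_w(x_2)=-\frac12\int_{-w}^w\int_0^1m_w\cdot e_1\,dx_3\,dx_1 .
\]
Then $m_w\wto v_*$, and the following holds.
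\begin{enumerate}
\item[(i)] \emph{(The wall is a graph.)} For all $x_2\in\T_{w\ell}$ outside a set of measure $o(w)$,
\[
\int_\R\int_0^1\big|m_w-\sgn(x_1-\gamma_w(x_2))e_1\big|^2dx_3\,dx_1\le e^{\sqrt{\ln w}}.
\]
\item[(ii)] \emph{(Angle.)} Uniformly for $e^{\sqrt{\ln w}}\le z\le we^{-\sqrt{\ln w}}$,
\[
\fint_{\T_{w\ell}}\bigg|\frac{|\gamma_w(x_2+z)-\gamma_w(x_2)|}{az}-1\bigg|\,dx_2\ \to\ 0 .
\]
\item[(iii)] \emph{(Amplitude and period.)} The distribution of $\gamma_w/w$ converges weakly to $p_*$. Moreover, let $z=z(w)$ be as in (ii), and let $n_w(x_1)$ be the number of points $x_2\in\T_{w\ell}$ with $\fint_0^z\gamma_w(x_2+s)\,ds=x_1$. Then $(a\ell)^{-1}n_w(wy_1)\,dy_1\wto p_*$.
\end{enumerate}
\end{theorem}

By (ii), the wall consists essentially of straight pieces of slope $\pm a$ and length $w^{1-o(1)}$. By (iii), it extends over a width comparable to $w$. Where $p_*$ has a density, the mean distance between neighbouring pieces at $x_1=wy_1$ is $w/(a\,p_*(y_1))$. The angle is thus independent of the background and of the applied field, whereas amplitude and period are set by them and by the sample.

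If $M$ and $H$ depend only on $y_1$, then $p_*$ is an equilibrium measure of logarithmic potential theory. It is the arcsine law if the total external field vanishes, and the semicircle law in a sufficiently strong field gradient (Proposition \ref{prp-limit}). A regular sawtooth has a uniform distribution, so it is not optimal in either case.

The functional $E_0$ is the stray field energy of the reduced thin--film theory \cite{DKMO}, evaluated on fields $ve_1$. The constraint $\p_1v\ge0$ records the cost of the walls.

\begin{remark}[Physical variables]
For a film of thickness $t$, the uncharged wall has energy $\bar\sigma=t^2\sigma(d/t,Q)$ per unit length. To leading order, the charged wall has
\[
\text{energy per unit length }\ t\sqrt{\tfrac8\pi\,\bar\sigma\ln(w/t)}\qquad\text{and opening angle }\ \frac1t\sqrt{\frac{2\pi\bar\sigma}{\ln(w/t)}}.
\]
If $\bar\sigma$ is replaced by $4dt\sqrt Q$, the first expression agrees with the formal extrapolation of the ground state energy in \cite{KS} to $\lambda\to\infty$.
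\end{remark}

Our error terms are not uniform in $d$ and $Q$. In particular, we make no claim about soft films whose width is comparable to the length of the N\'eel tail. We also do not determine the order in which long and short teeth follow each other.

\medskip

\textbf{Notation.} Constants $c,C>0$ may depend on $d,Q,\ell,M,H$ and on an assumed energy bound, and $w$ is always large. The Fourier transform $\hat f(\xi)$ is taken in $x'$ and is unitary; $\int d\xi$ includes the sum over the discrete variable. We write $\Delta_zf=f(\cdot+ze_2)-f$, and $u=\int_0^1m_1\,dx_3$ for $m\in\A_w$. Since $|m|=1$,
\begin{equation}\label{MM}
|\nabla m_1|\le\sqrt{1-m_1^2}\,|\nabla m|\le\frac{\loc(m)}{2d\sqrt Q}.
\end{equation}
Together with Poincar\'e's inequality in $x_3$ this gives
\begin{equation}\label{basic}
\|\nabla u\|_{L^1}+\|m-\chi ue_1\|_{L^2}^2+\int(1-u^2)\,dx'\le C\int\loc(m)\,dx .
\end{equation}

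\subsection{Overview and strategy for the proofs}

A zigzag of slope $\pm\alpha$ with $\alpha\gg1$ has length $\alpha$ per unit length of the strip and line charge $2/\alpha$. Its energy should be $\sigma\alpha+2\La/(\pi\alpha)$, which is least for $\alpha=a$. To reach the next term we must justify this with relative error $o(\La^{-1/2})$, without knowing what the wall looks like.

\medskip

\textbf{Liminf inequality.} We screen the stray field at a distance which is a power of $\La$. The screened energy is local. By cutting out boxes and turning them into competitors for \eqref{sigma}, we show that it controls $\|\Delta_zu\|_{L^1}$ with the sharp constant (Proposition \ref{prp-cell}). We then mollify $u$ at a scale $r$ with a cosine kernel. This turns a straight wall of slope $\pm a$ into an exact minimizer of a one--dimensional Modica--Mortola functional in the variable $x_1$. The potential term of that functional is controlled by the translation estimate. Its gradient term, integrated against $dr/r$, is controlled by the long--range stray field energy. No constant is lost in either step (Proposition \ref{prp-lower}), and Theorem \ref{thm2} follows from the case of near equality.

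\medskip

\textbf{Limsup inequality.} We tilt an almost optimal uncharged wall and lay it along a zigzag whose occupation density is $\frac12\p_1v$. A term linear in the tilt would contribute at order one. It is removed by choosing between the wall and its mirror image.

\medskip

Several tools are adapted from elsewhere. Comparison by reflection and cut--and--paste is used for nonlocal energies in \cite{ACO,OV}. Bounds obtained by mollifying the phase function go back to \cite{CKO,KO}, and sharp logarithmic estimates obtained by separating scales appear in \cite{DKO,KMN}. We also use Modica's inequality \cite{Modica} and the projection argument of \cite{HKL}.

\section{Proof of Theorem \ref{thm1} -- compactness and liminf inequality}

\subsection{The screened energy}

In this subsection $x'$ ranges over $\Sigma_N$ or over $\T_P\times\R$. For $0<\ka\le1$ let
\begin{equation}\label{Sk}
S_\ka[f]=\big\langle\nabla\cdot f,(\ka^2-\Delta)^{-1}\nabla\cdot f\big\rangle=\min_{h\in L^2}\int|h|^2+\ka^{-2}|\nabla\cdot(h+f)|^2\,dx .
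\end{equation}
The minimum is attained at $h=\nabla(\ka^2-\Delta)^{-1}\nabla\cdot f$. This definition only requires $\nabla\cdot f\in H^{-1}$, so it applies to $m\in\A_w$. We set
\begin{gather*}
T_\ka=S-S_\ka,\qquad \ee(m,h)=\loc(m)+|h|^2+\ka^{-2}|\nabla\cdot(h+m)|^2,\\
E^\ka[m]=\int\loc(m)\,dx+S_\ka[m]=\min_h\int\ee(m,h)\,dx .
\end{gather*}
Both $S_\ka$ and $T_\ka$ are nonnegative quadratic forms. For $0\le i\le j$ let
\[
\omega_{i,j}(\xi)=\frac1{2\sqrt{|\xi|^2+i^2}}-\frac1{2\sqrt{|\xi|^2+j^2}} .
\]

\begin{lemma}[Splitting of the stray field]\label{lem-split}
Let the vector field $f\in L^2$ and the function $\rho\in L^2$ be supported in the layer.
\begin{enumerate}
\item[(i)] $\displaystyle\langle\rho,(\ka^2-\Delta)^{-1}\rho\rangle\le\int_0^1\!\!\int\frac{|\hat\rho(\xi,x_3)|^2}{2\sqrt{|\xi|^2+\ka^2}}\,d\xi\,dx_3$.
\item[(ii)] $T_\ka[f]\le\frac\ka2\|f\|_{L^2}^2$.
\item[(iii)] If $f=\chi\,(g(x'),0)$, then $T_\ka[f]=\int\omega\,|\widehat{\nabla\cdot g}|^2d\xi$ with $\big(\frac1{2|\xi|}-\frac1\ka\big)_+\le\omega\le\omega_{0,\ka}$.
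\end{enumerate}
\end{lemma}

\begin{proof}
The operator $(k^2-\p_3^2)^{-1}$ has the kernel $e^{-k|x_3-y_3|}/(2k)\le1/(2k)$, which gives (i). Comparing symbols, we see that $T_\ka[f]\le\ka^2\langle f,(\ka^2-\Delta)^{-1}f\rangle$, so (ii) follows from (i).

In (iii) we have $\omega=J(|\xi|)-J(\sqrt{|\xi|^2+\ka^2})$, where $J(k)=\int_0^1\!\int_0^1\frac{e^{-k|s-t|}}{2k}\,ds\,dt$. The functions $J(k)$ and $\frac1{2k}-J(k)$ are both decreasing, and the second has values in $[0,\frac16]$. The bounds follow.
\end{proof}

The $L^2(\Sigma_N)$--norm of $\rho_w:=w^{-1}(\nabla\cdot M)(\cdot/w)$ does not depend on $w$. Hence $S_\ka[M_w]\le C/\ka$ by (i). If $\ka\ge\La^{-7}$ and one of $E_w[m]$, $E^\ka[m]$ is at most $Cw\sqrt\La$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{split}
E_w[m]=E^\ka[m]+T_\ka[m-M_w]+O(w^{2/3}).
\end{equation}

\subsection{Localization argument}

Let $L\ge2$ and $\ka=L^{-2}$. Consider $m\in H^1_{\rm loc}(\R^2\times[0,1];\Sp^2)$ and a field $h$ such that $\int_\R\ee(m,h)\,dx_3$ is locally integrable. For an interval $I=(b,b+L)$ put
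\[
\eps(y)=\int_{I\times\R}\ee(m,h)(x_1,y,x_3)\,dx_1dx_3 .
\]
Let $\eps_0(y)$ be the same integral with $I$ replaced by $(b,b+1)\cup(b+L-1,b+L)$. Let $s(y)\in\{\pm1\}$ be the sign of the mean $\bar m_1(y)$ of $m_1(\cdot,y,\cdot)$ over $I\times(0,1)$, with $s=1$ if the mean vanishes. We have $|m-se_1|^2=2(1-sm_1)$ and $1-|\bar m_1|\le(1-m_1^2)+|m_1-\bar m_1|$. So Poincar\'e's inequality in $L^1$ and \eqref{MM} yield
\begin{equation}\label{slice}
\int_{I\times(0,1)}|m(x_1,y,x_3)-s(y)e_1|^2dx_1dx_3\le CL\,\eps(y)\qquad\text{for a.e. }y.
\end{equation}

\begin{lemma}[Cut and paste]\label{lem-cut}
Let $z\ge L^4$. For a.e. $y$ with $s(y)\ne s(y+z)$ there is $\tilde m\in\W_{2L}$ with $\tilde m=\pm e_1$ for $\pm x_2\ge z+1$ and
\[
\tfrac12\EE[\tilde m]\le B(y):=\int_y^{y+z}\Big(\big(1+\tfrac CL\big)\eps+C\eps_0\Big)+CL\Big(\eps(y)+\eps(y+z)+\int_Y\eps\Big),
\]
where $Y=(y-L^2,y)\cup(y+z,y+z+L^2)$. The constant $C$ depends only on $d$ and $Q$.
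\end{lemma}

\begin{proof}
We may assume $b=0$.

\emph{Step 1: Reflection.} Let $R_\vartheta$ be the rotation about $e_1$ by the angle $\vartheta$. Extend $h+m$ from $\{0<x_1<L\}$ to a field $F$ on $\T_{2L}\times\R^2$ by $F(-x_1,x_2,x_3)=R_\pi F(x)$. The normal component $F_1$ is even. Hence $\nabla\cdot F$ is the odd extension of $\nabla\cdot(h+m)$ and has no singular part.

The same reflection of $m$ would be discontinuous. We set instead
\[
m^\circ(x)=R_{\vartheta(x_1)}m(|x_1|,x_2,x_3)\quad\text{for }|x_1|\le L,\qquad h^\circ=F-m^\circ .
\]
Here $\vartheta=0$ on $[0,L]$ and at $-L$, $\vartheta=\pi$ on $[-L+1,-1]$, and $\vartheta$ is affine on the two remaining unit intervals. Then $m^\circ$ is locally $H^1$ on $\T_{2L}\times\R\times[0,1]$.

Outside these two intervals, $\ee(m^\circ,h^\circ)$ is the even extension of $\ee(m,h)$. Inside them it is at most $C$ times this extension, because $|\p_\vartheta R_\vartheta m|^2=m_2^2+m_3^2$. So the integral of $\ee(m^\circ,h^\circ)$ over a slice $\{x_2=y'\}$ is at most $2\eps(y')+C\eps_0(y')$. By \eqref{slice}, the integral of $|f^\circ|^2$ over this slice is at most $CL\eps(y')$, where $f^\circ=m^\circ-\chi s(x_2)e_1$.

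\emph{Step 2: Truncation of the magnetization.} Let $\tilde s=s$ on $[y,y+z]$, $\tilde s=s(y)$ below this interval and $\tilde s=s(y+z)$ above it. Put $\tilde m=m^\circ$ for $x_2\in[y,y+z]$, and $\tilde m=\tilde se_1$ for $x_2\notin[y-1,y+z+1]$. In the two unit layers we interpolate between $m^\circ$ and $\tilde se_1$ with a weight affine in $x_2$, and project to $\Sp^2$ by Lemma \ref{lem-proj}. With $\tilde f=\tilde m-\chi\tilde se_1$, the lower layer contributes
\[
\int\loc(\tilde m)+|\tilde f|^2\le C\int|\nabla m^\circ|^2+|m^\circ-s(y)e_1|^2\le C\int_{y-1}^y\eps+CL\,\eps(y).
\]
In the last step we used the fundamental theorem of calculus in $x_2$ and \eqref{slice}. The upper layer is treated in the same way.

\emph{Step 3: Truncation of the field.} Let $\eta(x_2)$ be equal to $1$ on $[y,y+z]$, equal to $0$ outside $[y,y+z]\cup Y$, and affine on the components of $Y$. Then $|\eta'|\le\ka$. Put $\tilde h=\eta(h^\circ+f^\circ)-\tilde f$. Since $\chi se_1$ and $\chi\tilde se_1$ are divergence free,
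\[
\nabla\cdot(\tilde h+\tilde m)=\eta\,\nabla\cdot(h^\circ+m^\circ)+\eta'\,(h^\circ+f^\circ)\cdot e_2 .
\]
Thus $\ee(\tilde m,\tilde h)=\ee(m^\circ,h^\circ)$ for $x_2\in(y,y+z)$. For $x_2\in Y$ we have $\ee(\tilde m,\tilde h)\le\loc(\tilde m)+C(\ee(m^\circ,h^\circ)+|f^\circ|^2+|\tilde f|^2)$, and elsewhere $\ee(\tilde m,\tilde h)=0$. By \eqref{Sk} and Lemma \ref{lem-split}(ii),
\[
\int\loc(\tilde m)\,dx+S[\tilde f]\le\int\ee(\tilde m,\tilde h)\,dx+\frac1{2L^2}\|\tilde f\|_{L^2}^2\le2B(y).
\]
It remains to translate $\tilde m$ by $-ye_2$ and, if $s(y)=1$, to change its sign.
\end{proof}

Since $z\ge L^4$, integration over $\R$, or over a period, gives $\int B\,dy\le z\int((1+C/L)\eps+C\eps_0)\,dy$. If we also integrate over the position $b$ of the interval, then $\eps$ counts every point with weight $L$ and $\eps_0$ with weight $2$. Therefore
\begin{equation}\label{avg}
\iint B\,dy\,db\le z(L+C)\int\ee(m,h)\,dx .
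\end{equation}

\begin{proposition}[Consequences of the cell formula]\label{prp-cell}
Let $L\ge2$ and $\ka=L^{-2}$.
\begin{enumerate}
\item[(i)] For all $m\in\A_w$ and $z\in\R$,
\[
\|\Delta_zu\|_{L^1(\Sigma_N)}\le\frac2\sigma\Big(1+\frac CL\Big)\big(|z|+CL^4\big)E^\ka[m].
\]
\item[(ii)] There is $m^*\in\W_{2L}$ with $m^*=\pm e_1$ for $\pm x_2\ge L^4+1$ and $\EE[m^*]\le2L(\sigma+C/L)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $|z|\le L^4$ this follows from \eqref{basic}, so by symmetry let $z\ge L^4$. Take $h$ optimal in \eqref{Sk} and extend $m,h$ periodically. By Lemma \ref{lem-cut} and \eqref{sigma}, $B(y)\ge\sigma L$ for a.e. $y$ with $s(y)\ne s(y+z)$. Since $|u-s|=\frac12\int_0^1|m-se_1|^2dx_3$, estimate \eqref{slice} gives
\[
\int_{I\times\T_N}|\Delta_zu|\,dx'\le2L\,\big|\{y:s(y)\ne s(y+z)\}\big|+CL\int\eps\,dy\le\frac2\sigma\int B\,dy+CL\int\eps\,dy .
\]
Integrate over $b\in\R$, divide by $L$ and use \eqref{avg}.

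(ii) Choose $P$ and $m\in\W_P$ with $\EE[m]\le P(\sigma+1/L)$. Let $h$ be the stray field of $m$, so that $\int\ee(m,h)\,dx=\EE[m]$, and let $z=L^4$. By \eqref{avg}, with $b\in(0,P)$, there is $b$ with $\int_\R B\,dy\le z(\sigma L+C)$. Since $s=\pm1$ near $\pm\infty$, we have $\int(s(y+z)-s(y))\,dy=2z$. So the set $\{y:s(y)\ne s(y+z)\}$ has measure at least $z$, and $B\le\sigma L+C$ on a subset of positive measure. Now apply Lemma \ref{lem-cut}.
\end{proof}

\subsection{Estimate for the leading order terms}

Let $\phi(s)=\frac12\cos s$ and $k(s)=\frac2\pi\cos^2s$ for $|s|<\frac\pi2$, both extended by zero. They are probability densities. We write $\phi_r=\frac1r\phi(\frac\cdot r)$, $k_r=\frac1rk(\frac\cdot r)$ and $\Phi_r=\phi_r*\phi_r$. A point $s$ lies between two independent samples of $\phi$ with probability $\frac\pi4k(s)$. Hence, for Lipschitz $\gamma$,
\begin{equation}\label{between}
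\iint\phi_r(x-s)\phi_r(x-t)|\gamma(s)-\gamma(t)|\,ds\,dt\le\frac{\pi r}4(k_r*|\gamma'|)(x),\qquad\int\Phi_r(z)|z|\,dz=\frac{\pi r}4 .
\end{equation}

For $m\in\A_w$, let $U_r$ be the convolution of $u$ with $\phi_r$ in the variable $x_2$. With the universal constant $K$ of Lemma \ref{lem-K}, define $V_r$ by
\begin{equation}\label{V}
V_r+Kr\,\p_1V_r=U_r,\qquad V_r=-1\ \text{ for }x_1\le-w .
\end{equation}
Thus $V_r$ is the convolution of $U_r$ in $x_1$ with a one--sided exponential probability density. In particular $|V_r|\le1$, and $V_r\to1$ exponentially as $x_1\to\infty$. Squaring \eqref{V} and integrating, we get for every $x_2$
\begin{equation}\label{UV}
\int(1-V_r^2)\,dx_1=\int(1-U_r^2)\,dx_1+K^2r^2\int|\p_1V_r|^2dx_1 .
\end{equation}
Let $\Psi(s)=\int_0^s\sqrt{1-\tau^2}\,d\tau$. For $\alpha>0$ and every $x_2$,
\begin{equation}\label{Mod}
\mathcal M_{r,\alpha}(x_2):=\int\frac{\alpha r}2|\p_1V_r|^2+\frac{1-V_r^2}{2\alpha r}\,dx_1\ \ge\ \int|\p_1\Psi(V_r)|\,dx_1\ \ge\ \frac\pi2 .
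\end{equation}
We measure the defect in this inequality by
\[
X(r)=\fint_{\T_N}\Big(\frac2\pi\mathcal M_{r,a}-1\Big)dx_2\ \ge0 .
\]
Finally, with $\rho=\p_1u$, we put $r_0=\La^5$, $r_1=w\La^{-3}$ and
\[
E^{\rm low}=\int_{|\xi|\le\La^2/w}\frac{|\hat\rho-\hat\rho_w|^2}{2|\xi|}\,d\xi,\qquad E^{\rm mid}=\int_{\La^2/w<|\xi|\le\La^{-3}}\frac{|\hat\rho|^2}{2|\xi|}\,d\xi .
\]

\begin{proposition}[Lower bound]\label{prp-lower}
Let $m\in\A_w$ with $E_w[m]\le Cw\sqrt\La$, and let $\ka=\La^{-2}$. Then, for $\beta\in[\frac12,2]$,
\begin{align}
E_w[m]&\ge E^\ka[m]+E^{\rm mid}+E^{\rm low}-Cw\La^{-1/2},\label{low1}\\
\beta^{-1}E^\ka[m]+\beta E^{\rm mid}&\ge2\sigma aN-Cw\La^{-1/2}\ln\La.\label{low2}
\end{align}
Moreover,
\begin{equation}\label{low3}
G_w[m]\ge\frac{E^{\rm low}}w+\frac{4\ell}{\pi a}\int_{r_0}^{r_1}X(r)\frac{dr}r-C\La^{-1/2}\ln\La .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: Separation of scales.} By \eqref{split}, $E^\ka[m]$ and $T_\ka[m-M_w]$ are $O(w\sqrt\La)$. By \eqref{basic} and Lemma \ref{lem-split}(ii), $T_\ka[m-\chi ue_1]\le Cw\La^{-3/2}$. Replacing $m$ by $\chi ue_1$ in $T_\ka[m-M_w]$ therefore causes an error $O(w\La^{-1/2})$.

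In Lemma \ref{lem-split}(iii) we have $\omega\ge(1-2/\La)/(2|\xi|)$ for $|\xi|\le\La^{-3}$. Hence
\[
E_w[m]\ge E^\ka[m]+\int_{|\xi|\le\La^{-3}}\frac{|\hat\rho-\hat\rho_w|^2}{2|\xi|}\,d\xi-Cw\La^{-1/2}.
\]
Since $\int_{|\xi|>\La^2/w}|\hat\rho_w|^2/|\xi|\,d\xi\le Cw\La^{-2}$, we can drop $\hat\rho_w$ in the range $|\xi|>\La^2/w$ with an error $O(w\La^{-3/4})$. This proves \eqref{low1}. In particular, $E^{\rm mid}$ and $E^{\rm low}$ are $O(w\sqrt\La)$.

\emph{Step 2: The gradient term.} With $\tilde\phi(\tau)=\int\phi(s)e^{-i\tau s}ds$, we have
\[
\int_{r_0}^{r_1}\|\p_1V_r\|_{L^2}^2\,dr=\int A(\xi)|\hat\rho|^2d\xi,\qquad A(\xi)=\int_{r_0}^{r_1}\frac{\tilde\phi(r\xi_2)^2}{1+K^2r^2\xi_1^2}\,dr .
\]
We use a different bound for $A$ in each range of frequencies.

For $|\xi|\le\La^2/w$ we use $A\le r_1$. This range contributes at most
\[
r_1\big(4\La^2w^{-1}E^{\rm low}+2\|\rho_w\|^2_{L^2}\big)\le Cw\La^{-1/2}.
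\]
In the middle range, Lemma \ref{lem-K} gives $A\le\pi^2/(8|\xi|)$. For $|\xi|>\La^{-3}$ we use $\xi_1^2A\le C/r_0$. Averaging the inequality $\|u(\cdot+\zeta)-u\|_{L^2}^2\le2|\zeta|\|\nabla u\|_{L^1}$ over $|\zeta|\le\La^3$, we obtain $\int_{|\xi|>\La^{-3}}|\hat u|^2d\xi\le C\La^3E^\ka[m]$. So this range contributes at most $C\La^{-2}E^\ka[m]$. Altogether,
\begin{equation}\label{grad}
\int_{r_0}^{r_1}\|\p_1V_r\|_{L^2}^2\,dr\le\frac{\pi^2}4E^{\rm mid}+Cw\La^{-1/2}.
\end{equation}

\emph{Step 3: The potential term.} We have the identity
\[
\int(1-U_r^2)\,dx'=\int(1-u^2)\,dx'+\frac12\int\Phi_r(z)\|\Delta_zu\|_{L^2}^2\,dz,
\]
and $|\Delta_zu|^2\le2|\Delta_zu|$. We apply \eqref{basic}, \eqref{between} and Proposition \ref{prp-cell}(i) with $L=\La$. For $r\ge r_0$ this gives
\begin{equation}\label{pot}
\int(1-U_r^2)\,dx'\le\frac{\pi r}{2\sigma}\Big(1+\frac C\La\Big)E^\ka[m].
\end{equation}

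\emph{Step 4: Integration over scales.} Let $\alpha=\beta a$, so that $K^2/\alpha^2\le C/\La$. By \eqref{UV} and \eqref{pot},
\[
\int_{\T_N}\mathcal M_{r,\alpha}\,dx_2\le\Big(1+\frac C\La\Big)\Big(\frac{\alpha r}2\|\p_1V_r\|_{L^2}^2+\frac\pi{4\alpha\sigma}E^\ka[m]\Big).
\]
We integrate against $dr/r$, and use \eqref{grad}, $\ln(r_1/r_0)=\La-8\ln\La$ and $\La/\sigma=\pi a^2/2$. The result is
\[
\int_{r_0}^{r_1}\!\!\int_{\T_N}\mathcal M_{r,\alpha}\,dx_2\,\frac{dr}r\le\frac{\pi^2a}8\Big(\beta E^{\rm mid}+\beta^{-1}E^\ka[m]\Big)+Cw .
\]
By \eqref{Mod}, the left hand side is at least $\frac\pi2N(\La-8\ln\La)$. For $\beta=1$ it exceeds this value by $\frac\pi2N\int_{r_0}^{r_1}X\,dr/r$. Multiplying by $8/(\pi^2a)$ and using \eqref{a}, we obtain \eqref{low2} and, with \eqref{low1}, also \eqref{low3}.
\end{proof}

\subsection{Conclusion of proof}

\begin{proof}[Proof of Theorem \ref{thm1}(i) and (ii)]
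For both assertions we may assume $G_w[m_w]\le C$, so that Proposition \ref{prp-lower} applies. Along a subsequence, $u_w:=u(w\,\cdot)$ converges weakly$^*$ to some $v$, with $v=\pm1$ for $\pm y_1>1$.

By \eqref{low3}, $\int_{r_0}^{r_1}X\,dr/r\le C\sqrt\La$. So there are $r=r(w)\in(r_0,\sqrt w)$ with $X(r)\to0$. Since $\int\p_1\Psi(V_r)\,dx_1=\frac\pi2$, it follows from \eqref{Mod} that
\[
\int\big(\p_1\Psi(V_r)\big)_-\,dx'\le\frac\pi4NX(r)=o(w),\qquad\int(1-V_r^2)\,dx'\le CarN=o(w^2).
\]
As $r/w\to0$, the functions $V_r(w\,\cdot)$ converge weakly$^*$ to $v$. So do the functions $\frac4\pi\Psi(V_r)(w\,\cdot)$, because $|\frac4\pi\Psi(s)-s|\le C(1-s^2)$. The negative part of their $y_1$--derivative tends to zero in $L^1$. Hence $\p_1v\ge0$, which proves (i).

After rescaling, we have
\[
\frac{E^{\rm low}}w=\int_{|\xi|\le\La^2}\frac{|\widehat{\p_1u_w}-\widehat{\nabla\cdot M}|^2}{2|\xi|}\,d\xi .
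\]
The Fourier transforms converge pointwise, since $u_w-v$ is supported in $\{|y_1|\le1\}$. By Fatou's lemma,
\begin{equation}\label{fatou}
\liminf_{w\to\infty}E^{\rm low}/w\ge E_0[v].
\end{equation}
Together with \eqref{low3} this proves (ii).
\end{proof}

\section{Proof of Theorem \ref{thm1} -- limsup inequality}

In this section $\ka=\La^{-7}$.

\subsection{Tilted walls}

\begin{lemma}[Tilted wall]\label{lem-tilt}
For $|\theta|\le1$ there is a pair $(m^\theta,h^\theta)$, invariant under translation by $2\La(1,\theta,0)$, such that $m^\theta\in H^1_{\rm loc}(\R^2\times[0,1];\Sp^2)$, $m^\theta=\pm e_1$ for $\pm(x_2-\theta x_1)\ge\La^4+1$, and
\[
\frac1{2\La}\int_{\{0<x_1<2\La\}}\ee(m^\theta,h^\theta)\,dx\le\sigma+\frac C\La+C\theta^2\ln\La .
\]
\end{lemma}

\begin{proof}
Let $m^*$ be given by Proposition \ref{prp-cell}(ii) with $L=\La$. Let $h^*$ be its stray field, so that $\nabla\cdot(h^*+m^*)=0$. Put $g=\chi\,\p_2m_1^*$ and $\varphi=(\ka^2-\Delta)^{-1}g$. By \eqref{MM}, we have $\|\Delta_zm_1^*\|_{L^2}^2\le C\La\min\{z^2,z\}$ for $z>0$. Furthermore,
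\[
\frac{\xi_2^2}{\sqrt{\xi_2^2+\ka^2}}\le C\int_0^{1/\ka}\frac{|e^{iz\xi_2}-1|^2}{z^2}\,dz .
\]
So Lemma \ref{lem-split}(i) gives
\begin{equation}\label{corr}
\int|\nabla\varphi|^2+\ka^2\varphi^2\,dx\le C\int_0^{1/\ka}\|\Delta_zm_1^*\|_{L^2}^2\frac{dz}{z^2}\le C\La\ln\La .
\end{equation}
With the shear $s_\theta(x)=(x_1,x_2-\theta x_1,x_3)$ and $F=h^*-\theta\nabla\varphi$, we try
\[
m^\theta=m^*\circ s_\theta,\qquad h^\theta=(F+\theta F_1e_2)\circ s_\theta .
\]
Then $\nabla\cdot m^\theta=(\nabla\cdot m^*-\theta g)\circ s_\theta$ and $\nabla\cdot h^\theta=(\nabla\cdot F)\circ s_\theta$. Hence
\[
\nabla\cdot(h^\theta+m^\theta)=-\theta\ka^2\varphi\circ s_\theta .
\]
The shear preserves volume, so the energy of this pair per period is a polynomial $q(\theta)$ of degree at most four, with $q(0)=\EE[m^*]$. By \eqref{corr}, its coefficients are $O(\La\ln\La)$. Consequently
\[
\min\{q(\theta),q(-\theta)\}\le\tfrac12\big(q(\theta)+q(-\theta)\big)\le\EE[m^*]+C\theta^2\La\ln\La .
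\]
If the minimum is $q(-\theta)$, we take instead the mirror image of $(m^{-\theta},h^{-\theta})$ under $f\mapsto R_\pi f(-x_1,x_2,x_3)$. This map preserves the energy and the values $\pm e_1$, and it reverses the tilt.
\end{proof}

\subsection{Construction of recovery sequence}

\begin{definition}
We call $v\in\A_0$ a \emph{step profile} if there are $b\in(0,1)$, a partition of $(-b,b)$ into finitely many equal cells, and a partition of $\T_\ell$ into finitely many intervals $J$, with the following properties. The measure $\frac12\p_1v$ is concentrated on $\{|y_1|<b\}$. On each product of a cell and an interval $J$ it has a constant positive density, whose integral over the cell is rational.
\end{definition}

\begin{lemma}[Density]\label{lem-dense}
If $v\in\A_0$ and $E_0[v]<\infty$, then there are step profiles $v_n$ which converge weakly$^*$ to $v$ and satisfy $E_0[v_n]\to E_0[v]$.
\end{lemma}

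\begin{proof}
The measure $\p_1v$ is nonnegative, has $y_2$--marginal $2\,dy_2$ and belongs to $H^{-1/2}(\Sigma_\ell)$. We modify it in five steps. We contract it slightly in $y_1$, mollify it, form a convex combination with the uniform density on $(-b,b)\times\T_\ell$, pass to averages over small rectangles, and adjust these to rational masses. Each step can be done so as to preserve positivity and the marginal, with an arbitrarily small error in $H^{-1/2}$.

This gives step profiles with $\p_1v_n\to\p_1v$ in $H^{-1/2}$ and weakly as measures. The Fourier transforms of $\p_1v_n-\nabla\cdot M$ converge pointwise. By charge neutrality they are bounded by $C|\xi|$. So the low frequencies in $E_0[v_n]$ converge as well.
\end{proof}

By a diagonal argument it suffices to prove Theorem \ref{thm1}(iii) for a step profile $v$. For the rest of this section, constants may depend on $v$.

\medskip

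\emph{The zigzag.} For each $J$ choose integers $n_1,n_2,\dots\ge1$ proportional to the masses of the cells, numbered from left to right. Consider the following closed path, which starts at $-b$. For $i=1,2,\dots$ it crosses the $i$--th cell $2n_i-1$ times in succession, and at the end it returns from $b$ to $-b$. The path crosses the $i$--th cell $2n_i$ times. At constant speed its occupation density is therefore $\frac12\p_1v(\cdot,y_2)$, $y_2\in J$.

Let $T_J$ be the length of the path. As $y_2$ runs through $J$, let $\Gamma_w(y_2)$ run $\lfloor a|J|/T_J\rfloor$ times through the path at a constant speed $a_J$. Then $|a_J-a|\le C$, and
\begin{equation}\label{weak}
\sgn(y_1-\Gamma_w(y_2))\to v\qquad\text{weakly}^*\text{ as }w\to\infty .
\end{equation}
Let $u^0(x')=\sgn(x_1-w\Gamma_w(x_2/w))$, and let $Z$ be its jump set. This polygon has at most $Ca$ edges per period. They occupy horizontal strips with disjoint interiors, and each has horizontal length at least $cw$.

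\medskip

\emph{The magnetization.} Let $m^0=\chi(\sin\vartheta,\cos\vartheta,0)$, where $\vartheta=\frac\pi2u^0\min\{1,\operatorname{dist}(x',Z)\}$. For an edge $e=\{x_2=l_e(x_1),\ x_e^-\le x_1\le x_e^+\}$ define the tube
\[
D_e=\big\{x_e^-+\La^{10}<x_1<x_e^+-\La^{10},\ \ |x_2-l_e(x_1)|<2\La^9\big\}.
\]
Since $|l_e'|\ge c\La^{-1/2}$, the tube lies in the horizontal strip of $e$, at distance more than $1$ from the boundary of the strip. In particular the tubes are disjoint.

Let $(m^e,h^e)$ be the pair from Lemma \ref{lem-tilt} with $\theta=l_e'$, translated to $e$. We choose its sign so that $m^e=m^0$ in $D_e\cap\{|x_2-l_e|\ge\La^4+1\}$.

Let $\zeta_e=\zeta'_e(x_1)\,\zeta''(x_2-l_e(x_1))$ be a product of two piecewise affine cut--off functions. The factor $\zeta'_e$ rises from $0$ to $1$ in the two \emph{end layers} of $D_e$, which have width $1$. The factor $\zeta''$ equals $1$ on $[-\La^9,\La^9]$ and $0$ outside $[-2\La^9,2\La^9]$.

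Outside the tubes we put $m=m^0$ and $h=0$. In $D_e$ we let $m$ be the projection of $\zeta'_em^e+(1-\zeta'_e)m^0$ from Lemma \ref{lem-proj}, and we define $h$ by
\[
h+m=\zeta_e(h^e+m^e)+(1-\zeta_e)m^0 .
\]
Then $m\in\A_w$, because $b<1$. Moreover $m=\chi u^0e_1$ outside the $(\La^4+1)$--neighbourhood of $Z$, so that
\begin{equation}\label{close}
\|m-\chi u^0e_1\|_{L^2}^2\le C\La^4aw .
\end{equation}
By \eqref{weak} and \eqref{close}, the configurations $m=m_w$ satisfy $m_w\wto v$.

\subsection{Estimate for recovery sequence}

\begin{lemma}[Short--range terms]\label{lem-short}
We have $E^\ka[m]\le w\sum_J|J|\,\sigma a_J+o(w)$.
\end{lemma}

\begin{proof}
In $D_e$, away from the end layers, we have $m=m^e$, $h=\zeta_eh^e$ and
\[
\nabla\cdot(h+m)=\zeta_e\nabla\cdot(h^e+m^e)+\nabla\zeta_e\cdot h^e,\qquad\ka^{-1}|\nabla\zeta_e|\le C\La^{-2}.
\]
Hence $\ee(m,h)\le(1+C\La^{-2})\,\ee(m^e,h^e)$ there.

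An end layer has area $4\La^9$, and the energy of $(m^e,h^e)$ above it is $O(\La)$. By Lemma \ref{lem-proj}, it contributes at most $\La^C$. Outside the tubes, $\ee(m,h)\le C\ka^{-2}$, and $\ee(m,h)$ vanishes except in the layer above a set of area $Ca\La^{10}$.

The edges belonging to $J$ have total horizontal length $w|J|a_J$, and $|l_e'|^2\le C/\La$. So Lemma \ref{lem-tilt} gives
\[
E^\ka[m]\le w\sum_J|J|\,a_J\Big(\sigma+\frac{C\ln\La}\La\Big)+\La^C.\qedhere
\]
\end{proof}

\begin{lemma}[Long--range terms]\label{lem-long}
We have $T_\ka[m-M_w]\le w\sum_J\frac{2\La|J|}{\pi a_J}+wE_0[v]+o(w)$.
\end{lemma}

\begin{proof}
By \eqref{close} and Lemma \ref{lem-split}(ii), $T_\ka[m-\chi u^0e_1]\le Cw\La^{-5/2}$. The claimed bound is $O(w\sqrt\La)$. By the Cauchy--Schwarz inequality, it is thus enough to prove it with $\chi u^0e_1$ in place of $m$.

Let $\mu_w=\p_1\sgn(y_1-\Gamma_w(y_2))$. This is the image of $2\,ds$ under $Y(s)=(\Gamma_w(s),s)$. Let $\nu_w=\mu_w-\nabla\cdot M$ and fix $j\ge1$. After rescaling, Lemma \ref{lem-split}(iii) gives
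\[
\frac1wT_\ka[\chi u^0e_1-M_w]\le\int\omega_{0,w}|\hat\nu_w|^2d\xi=\int\omega_{0,j}|\hat\nu_w|^2d\xi+\int\omega_{j,w}|\hat\nu_w|^2d\xi .
\]
We have $|\hat\nu_w|\le C\min\{1,|\xi|\}$ and $\omega_{0,j}\le\min\{\frac1{2|\xi|},\frac{j^2}{|\xi|^3}\}$. By \eqref{weak} and dominated convergence, the first integral on the right converges to a limit which is at most $E_0[v]$.

The multiplier $\omega_{j,w}$ corresponds to the kernel
\[
\mathcal K(|y|)=\frac{e^{-j|y|}-e^{-w|y|}}{4\pi|y|}=\frac1{4\pi}\int_j^we^{-\tau|y|}\,d\tau
\]
on $\R^2$. It is positive, radially decreasing and has integral at most $1/(2j)$. Since $\nabla\cdot M$ is bounded and integrable, the terms containing it are $O(1/j)$. There remains
\[
4\int_0^\ell\!\int_\R\mathcal K(|Y(s)-Y(t)|)\,ds\,dt .
\]
If $s$ and $t$ belong to the same edge, then $|Y(s)-Y(t)|\ge a_J|s-t|$. These pairs contribute at most
\[
4\sum_J|J|\int_\R\mathcal K(a_J|s|)\,ds=\sum_J\frac{2|J|}{\pi a_J}\ln\frac wj .
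\]
Now let $t$ run through the parameter interval $I_e$ of an edge, and let $s\notin I_e$. We estimate $|s-t|\ge\operatorname{dist}(s,I_e)$ and take $\Gamma_w(t)-\Gamma_w(s)$ as a variable of integration. This gives
\[
\int_{\R\setminus I_e}\int_{I_e}\mathcal K(|Y(s)-Y(t)|)\,dt\,ds\le\frac1{a_J}\int_{\R^2}\mathcal K(|y|)\,dy\le\frac C{aj}.
\]
The sum over the at most $Ca$ edges is $O(1/j)$. All these constants are independent of $j$, and we let first $w\to\infty$ and then $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}(iii)]
By \eqref{a} and since $|a_J-a|\le C$,
\[
\sigma a_J+\frac{2\La}{\pi a_J}=2\sigma a+\sigma\frac{(a_J-a)^2}{a_J}=2\sigma a+o(1).
\]
So \eqref{split} and Lemmas \ref{lem-short} and \ref{lem-long} give $\limsup G_w[m_w]\le E_0[v]$.
\end{proof}

\section{Proof of Theorem \ref{thm2} -- structure of minimizers}

We drop the index $w$ from $m_w$ and $\gamma_w$, and let $\ka=\La^{-2}$. All averages are over $\T_N$.

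\medskip

\emph{Step 1: Consequences of minimality.} After division by $w$, the Zeeman term is bounded and continuous with respect to $\wto$. By Theorem \ref{thm1} and the uniqueness of $v_*$, we get $m\wto v_*$ and $G_w[m]\to E_0[v_*]$. Hence, by \eqref{low3} and \eqref{fatou},
\begin{equation}\label{smallX}
\int_{r_0}^{r_1}X(r)\frac{dr}r=o(\sqrt\La).
\end{equation}
Let $(A_1,A_2)$ be a limit point of $(E^\ka[m],E^{\rm mid})/(\sigma aN)$. By \eqref{low1} and \eqref{low2}, $A_1+A_2\le2\le A_1/\beta+\beta A_2$ for all $\beta\in[\frac12,2]$. This forces $A_1=A_2=1$. Proposition \ref{prp-cell}(i) now yields, uniformly in $z$,
\begin{equation}\label{mean}
\fint|\Delta_z\gamma|\le\frac1{2N}\|\Delta_zu\|_{L^1}\le(1+o(1))\,a\,(|z|+C\La^4).
\end{equation}
By \eqref{smallX}, there are three scales
\[
r_\circ\in\big(e^{\sqrt\La/8},e^{\sqrt\La/4}\big),\qquad r_-\in\big(e^{\sqrt\La/3},e^{\sqrt\La/2}\big),\qquad r_+\in\big(we^{-\sqrt\La/2},we^{-\sqrt\La/4}\big)
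\]
at which $X(r)\to0$. For such $r$, call $x_2$ \emph{good} if $\frac2\pi\mathcal M_{r,a}(x_2)-1\le\sqrt{X(r)}$. The points which are not good have relative measure $o(1)$. By Lemma \ref{lem-1d}, for each good $x_2$ there is $c=c(x_2)\in\R$ with
\begin{equation}\label{profile}
\int\Big|V_r(x_1,x_2)-\sn\Big(\frac{x_1-c}{ar}\Big)\Big|\,dx_1=o(ar),
\end{equation}
uniformly in $x_2$.

\medskip

\emph{Step 2: Proof of (i).} Let $D(s)=\int|u(x_1,s)-\sgn(x_1-\gamma(s))|\,dx_1$. By the definition of $\gamma$, the integral without the absolute value vanishes. It follows that $D(s)\le2\int|u(x_1,s)-\sgn(x_1-c)|\,dx_1$ for every $c\in\R$.

Since $|u|\le1$, we have $|u-\sgn(x_1-c)|=1-u\sgn(x_1-c)$, which is affine in $u$. For good $x_2$, we therefore obtain from \eqref{V} and \eqref{profile}
\[
\tfrac12(\phi_r*D)(x_2)\le\int|U_r-\sgn(x_1-c)|\,dx_1\le\int|V_r-\sgn(x_1-c)|\,dx_1+2Kr\le Car .
\]
We take $r=r_\circ$ and put $D_0=e^{\sqrt\La/3}$, so that $ar=o(D_0)$. Then
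\begin{equation}\label{graph}
\fint\min\{D/D_0,1\}=\fint\phi_r*\min\{D/D_0,1\}\ \to\ 0 .
\end{equation}
The integral in (i) equals $2D(x_2)$, so (i) follows.

\medskip

\emph{Step 3: A local lower bound for the slope.} Let $r\in\{r_-,r_+\}$, and let $U^0_r$ be the convolution of $\sgn(x_1-\gamma(x_2))$ with $\phi_r$ in $x_2$. Then
\[
\frac12\int\big(1-(U_r^0)^2\big)\,dx_1=\iint\phi_r(x_2-s)\phi_r(x_2-t)|\gamma(s)-\gamma(t)|\,ds\,dt=:g_r[\gamma](x_2).
\]
For good $x_2$, consider the interval $I=\{|x_1-c|\le\frac\pi2ar\}$. By \eqref{profile}, $\int_I(1-V_r^2)\,dx_1=(\frac\pi2+o(1))ar$. By \eqref{V} and since $\mathcal M_{r,a}(x_2)\le C$,
\[
\int_I|U_r-V_r|\,dx_1\le Kr|I|^{1/2}\Big(\int|\p_1V_r|^2dx_1\Big)^{1/2}\le Cr=o(ar).
\]
Finally, $\int_I|U_r-U_r^0|\,dx_1\le\phi_r*\min\{D,2\pi ar\}$. The average of the right hand side is $o(ar)$ by \eqref{graph}, because $D_0\le ar$. Together these estimates show that $\fint(\frac\pi4ar-g_r[\gamma])_+=o(ar)$.

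Let $\bar\gamma=\fint_0^{\La^5}\gamma(\cdot+s)\,ds$, which is a Lipschitz function. By \eqref{mean},
\begin{equation}\label{bar}
\fint|\bar\gamma'|\le(1+o(1))a,\qquad\fint|\gamma-\bar\gamma|\le Ca\La^5 .
\end{equation}
Since $\La^5=o(r)$, we conclude that
\begin{equation}\label{local}
\fint\Big(\frac\pi4ar-g_r[\bar\gamma]\Big)_+=o(ar)\qquad\text{for }r\in\{r_-,r_+\}.
\end{equation}

\medskip

\emph{Step 4: Proof of (ii).} Let $z$ be in the stated range, so that $r_-=o(z)$ and $z=o(r_+)$ uniformly. Put $P(s)=\int_s^{s+z}|\bar\gamma'|$.

By \eqref{between} and \eqref{local} with $r=r_-$, we have $\fint(a-k_{r_-}*|\bar\gamma'|)_+=o(a)$. In view of the bound for the mean in \eqref{bar}, this improves to $\fint|a-k_{r_-}*|\bar\gamma'||=o(a)$. Integrating over intervals of length $z$, we get
\begin{equation}\label{P}
\fint|P-az|\le o(az)+Car_-=o(az).
\end{equation}
Next, the function $\delta(z')=\fint|\Delta_{z'}\bar\gamma|$ is even, subadditive and at most $2a|z'|$. Hence $\delta(z')\le\frac{|z'|}z\delta(z)+2az$. By \eqref{local} with $r=r_+$ and \eqref{between},
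\[
(1-o(1))\frac\pi4ar_+\le\fint g_{r_+}[\bar\gamma]=\int\Phi_{r_+}(z')\delta(z')\,dz'\le\frac{\pi r_+}{4z}\delta(z)+2az .
\]
So $\delta(z)\ge(1-o(1))az$. Since $|\Delta_z\bar\gamma|\le P$ pointwise, \eqref{P} gives $\fint\big||\Delta_z\bar\gamma|-az\big|=o(az)$. By \eqref{bar} we may replace $\bar\gamma$ by $\gamma$.

\medskip

\emph{Step 5: Proof of (iii).} Since $D\le4w$, \eqref{graph} implies $\fint D=o(w)$. Hence $\sgn(y_1-\gamma(wy_2)/w)$ converges weakly$^*$ to $v_*$. Differentiating in $y_1$ and integrating in $y_2$, we see that the distribution of $\gamma/w$ converges to $p_*$.

Let $\gamma^z=\fint_0^z\gamma(\cdot+s)\,ds$. Then $(\gamma^z)'=\Delta_z\gamma/z$, and $\fint|\gamma^z-\gamma|\le Caz=o(w)$ by \eqref{mean}. For $\varphi\in C([-1,1])$, the area formula and (ii) give
\[
\frac1{a\ell}\int\varphi(y_1)\,n_w(wy_1)\,dy_1=\fint\varphi\Big(\frac{\gamma^z}w\Big)\frac{|\Delta_z\gamma|}{az}\ \to\ \int\varphi\,dp_* .
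\]
This completes the proof of Theorem \ref{thm2}.\qed

\section{Solution of the limit problem}

Suppose that $M\in C^2$ and $H$ depend only on $y_1$. The \emph{total external field} is then the sum of the applied field and the field of the background,
\[
H_{\rm tot}(s)=H(s)+\frac1{2\pi}\,{\rm p.v.}\!\int\frac{M_1'(t)}{s-t}\,dt .
\]

\begin{proposition}[Solution of limit model]\label{prp-limit}
For all $M$ and $H$, the functional $E_0^H$ has a unique minimizer $v_*$ in $\A_0$. If $M\in C^2$ and $H$ depend only on $y_1$, then so does $v_*$, and the following holds.
\begin{enumerate}
\item[(i)] If $H_{\rm tot}=0$ on $[-1,1]$, then $dp_*=\frac{ds}{\pi\sqrt{1-s^2}}$ and $v_*=\frac2\pi\arcsin y_1$ on $[-1,1]$. The linear profile of a regular sawtooth has an energy which is larger by $\frac2\pi(\frac32-2\ln2)\ell$.
\item[(ii)] If $H_{\rm tot}(s)=gs$ on $[-1,1]$ with $g\ge\frac2\pi$, then $dp_*=\frac2{\pi R^2}\sqrt{(R^2-s^2)_+}\,ds$ with $R^2=\frac2{\pi g}$.
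\end{enumerate}
\end{proposition}

\begin{proof}
The set $\A_0$ is convex and weakly$^*$ compact. The functional $E_0^H$ is lower semicontinuous by Fatou's lemma, finite on smooth profiles, and strictly convex where it is finite. This gives existence and uniqueness.

In the one--dimensional case, uniqueness and translation invariance imply $v_*=v_*(y_1)$. For $v=v(y_1)$, the measure $p=\frac12v'$ is a probability measure on $[-1,1]$. On neutral measures, the multiplier $|\xi_1|^{-1}$ corresponds to the kernel $\frac1\pi\ln\frac1{|s|}$. Expanding the square and integrating the Zeeman term by parts, we obtain
\[
\frac{E_0^H[v]}\ell=\frac2\pi\Big(\iint\ln\frac1{|s-t|}\,dp(s)\,dp(t)+\int\mathcal V\,dp\Big)+{\rm const},\qquad\mathcal V'=2\pi H_{\rm tot}.
\]
We now use two classical facts \cite{ST}. For $\mathcal V=0$, the bracket is minimized among probability measures on $[-1,1]$ by the arcsine law, with value $\ln2$. For $\mathcal V=2s^2/R^2$, it is minimized among probability measures on $\R$ by the semicircle law on $[-R,R]$. For the uniform measure on $[-1,1]$, the double integral equals $\frac32-\ln2$. The assertions follow.
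\end{proof}

\appendix

\section{Auxiliary estimates}

The first lemma is the projection argument of \cite{HKL}.

\begin{lemma}[Projection]\label{lem-proj}
Let $f$ be a locally $H^1$ vector field with $|f|\le1$, and with $|f|=1$ outside a bounded set $D$. Then there is an $\Sp^2$--valued, locally $H^1$ field $\tilde f$, equal to $f$ outside $D$, such that
\[
\int_D|\nabla\tilde f|^2\le C\int_D|\nabla f|^2,\qquad|\tilde f-p|\le C|f-p|\quad\text{for all }p\in\Sp^2 .
\]
The constant $C$ is universal.
\end{lemma}

\begin{proof}
For $q\in\R^3$ with $|q|<\frac12$, let $\Pi_q(y)$ be the point where the ray from $q$ through $y$ meets $\Sp^2$. This map fixes $\Sp^2$ and satisfies $|\nabla\Pi_q(y)|\le C/|y-q|$. The integral $\int_{|q|<1/2}|y-q|^{-2}dq$ is bounded in $y$. So we can choose $q$ such that $f\ne q$ a.e. and $\int_D|\nabla f|^2|f-q|^{-2}\le C\int_D|\nabla f|^2$.

Put $\tilde f=\Pi_q(f)$. The gradient bound follows from the chain rule for the Lipschitz maps $\min\{1,n|y-q|\}\Pi_q(y)$ as $n\to\infty$. The last estimate holds for $|f-p|\le\frac14$ by the bound on $\nabla\Pi_q$, and it is trivial otherwise.
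\end{proof}

\begin{lemma}[Integration over scales]\label{lem-K}
Let $\tilde\phi(\tau)=\int\phi(s)e^{-i\tau s}ds$. There is a universal constant $K>0$ such that
\[
\int_0^\infty\frac{\tilde\phi(r\xi_2)^2}{1+K^2r^2\xi_1^2}\,dr\le\frac{\pi^2}{8|\xi|}\qquad\text{for all }\xi\in\R^2\setminus\{0\}.
\]
\end{lemma}

\begin{proof}
By Plancherel's identity, $\int_0^\infty\tilde\phi^2=\pi\int\phi^2=\pi^2/8$. The function
\[
g(s)=\frac8{\pi^2}\int_0^\infty\frac{\tilde\phi(r)^2}{1+s^2r^2}\,dr
\]
is continuous and satisfies $0<g(s)<1$ for $s>0$. Moreover $g(s)\le1-cs^2$ for $s\le1$, and $g(s)\le C/s$. Hence $(g(s)^{-2}-1)/s^2$ has a positive lower bound $K^{-2}$ on $(0,\infty)$. This means that $g(Ks)\le(1+s^2)^{-1/2}$.

For $\xi_2\ne0$, the integral in the lemma equals $\frac{\pi^2}{8|\xi_2|}g(K|\xi_1/\xi_2|)$, and the claim follows. The case $\xi_2=0$ is obtained by Fatou's lemma.
\end{proof}

Let $\sn(s)=\sin s$ for $|s|\le\frac\pi2$, and $\sn(s)=\sgn s$ otherwise.

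\begin{lemma}[Stability of the one--dimensional profile]\label{lem-1d}
Let $V_n\in H^1_{\rm loc}(\R;[-1,1])$ satisfy $V_n(\pm\infty)=\pm1$ and $\frac12\int|V_n'|^2+(1-V_n^2)\,ds\to\frac\pi2$. Then $V_n(\cdot+c_n)-\sn\to0$ in $L^1(\R)$ for suitable $c_n\in\R$.
\end{lemma}

\begin{proof}
After a translation, $V_n(0)=0$. The energy equals $\frac\pi2+\frac12\int(V_n'-\sqrt{1-V_n^2})^2ds$. So every locally uniform limit $V$ solves $V'=\sqrt{1-V^2}$ with $V(0)=0$, and therefore $V=\sn$.

The function $\sn$ has energy $\frac\pi2$ on $(-\frac\pi2,\frac\pi2)$. By lower semicontinuity, the energy of $V_n$ outside this interval tends to zero. That energy bounds the variation of $\Psi(V_n)$, so for large $n$ we have $\pm V_n>0$ on $\{\pm s>\frac\pi2\}$. On these sets $|V_n-\sn|\le1-V_n^2$, which tends to zero in $L^1$.
\end{proof}

\end{document}
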